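\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{claim}{Claim}[theo]
\newtheorem*{prob}{Open problem}
\newenvironment{claimproof}{\noindent\textit{Proof of the claim.}}{\hfill$\blacksquare$\medskip}
\DeclareMathOperator{\eg}{eg}
\DeclareMathOperator{\tw}{tw}

\title{A linear bound for the minimal excluded minors\\ for a nonorientable surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every surface has finitely many minimal excluded minors. Houdaigoui and Kawarabayashi recently gave the upper bound $g^{2+o(1)}$ on their order, where $g$ is the Euler genus of the surface, and conjectured that the true bound is almost linear.

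We show that the answer depends on orientability. Every minimal excluded minor for the nonorientable surface of Euler genus $g$, or for the class of graphs of Euler genus at most $g$, has $O(g)$ vertices and edges. This is optimal. For the orientable surface of Euler genus $g$, the linear bound holds for the excluded minors whose own Euler genus is at least $g-O(1)$. It fails in general: known results on projective-planar graphs give excluded minors with more than $g^2/2$ vertices.

The main ingredient is a linear isoperimetric inequality. In the graphs to which the upper bound applies, a planar piece attached to the rest of the graph through $k$ vertices has $O(k)$ edges, with a constant that does not depend on $g$.
\end{abstract}

\section{Introduction}

A graph is a \emph{(minimal) excluded minor} for a surface $S$ if it does not embed in $S$ while all its proper minors do. The sphere has two excluded minors, $K_5$ and $K_{3,3}$, and the projective plane has $35$ \cite{GHW,Arch81}. The list is not known for any other surface. Its finiteness was proved by Archdeacon and Huneke \cite{AH} for nonorientable surfaces and by Robertson and Seymour \cite{GM8} for all surfaces. Shorter proofs are due to Thomassen \cite{Tho} and Mohar \cite{Moh}.

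How large can an excluded minor be? Disjoint copies of $K_{3,3}$ give examples whose order is linear in the Euler genus. Seymour obtained the first general upper bound.

\begin{theo}[\cite{Sey}]
An excluded minor for a surface of Euler genus $g$ has at most $2^{2^{(3g+9)^9}}$ vertices.
\end{theo}

Houdaigoui and Kawarabayashi lowered this to $g^{O(\log^3 g)}$ in \cite{HKa}. In \cite{HKb} they state the following bound, which is the best we know of.

\begin{theo}[\cite{HKb}]\label{thm:HK}
An excluded minor for a surface of Euler genus $g$ has at most $g^2(\log g)^{O((\log\log g)^3)}$ vertices.
\end{theo}

They conjecture that an almost linear bound holds, and they expect that an exponent below $2$ needs new techniques. We determine the exact order of growth for nonorientable surfaces.

\begin{theo}\label{thm:main}
There is an absolute constant $c$ such that, for every $g\ge1$, every excluded minor for the nonorientable surface of Euler genus $g$ has at most $cg$ vertices and at most $cg$ edges. The same holds for the excluded minors for the class of graphs of Euler genus at most $g$. In both cases the largest order of an excluded minor is $\Theta(g)$.
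\end{theo}

Our proof applies to orientable surfaces too, provided that the Euler genus $\eg(G)$ of the graph is not far below that of the surface.

\begin{theo}\label{thm:general}
For every integer $\delta\ge0$ there is a constant $c_\delta$ with the following property. If $G$ is an excluded minor for a surface of Euler genus $g$, orientable or not, and $\eg(G)\ge g-\delta$, then $G$ has at most $c_\delta(g+1)$ edges.
\end{theo}

The proof of Theorem~\ref{thm:HK} starts from the remark that $\eg(G)\in\{g+1,g+2\}$ and works under this assumption throughout. The case $\delta=0$ of Theorem~\ref{thm:general} therefore gives a linear bound for every graph treated by that proof. The assumption is not automatic, however, and without some hypothesis of this kind the conjecture is false.

\begin{theo}\label{thm:lower}
For every even $g\ge2$, the orientable surface of Euler genus $g$ has an excluded minor $G$ with $\eg(G)=1$ that has $(g+2)(2g+3)$ edges and more than $(g+2)^2/2$ vertices.
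\end{theo}

Theorem~\ref{thm:lower} is a short deduction from theorems of Fiedler, Huneke, Richter and Robertson \cite{FHRR} and of Randby \cite{Ran}. It shows that no bound valid for all surfaces can have an exponent below $2$. We do not prove a matching upper bound for orientable surfaces; see Section~\ref{sec:conclusion}.

\paragraph{Technical contributions over \cite{HKa,HKb}.}
We use no result of these two papers, but we owe them two ideas. The first, from \cite{HKa}, is that the genus wasted by an embedding of $G-e$ grows exponentially along nested cycles around $e$. The second, from \cite{HKb}, is that this waste is limited by the size of a separator. We give a short proof of the resulting logarithmic bound, using Menger's theorem and Euler's formula for a double wheel. We then add two new steps. A planar piece with a bounded number of attachments has bounded size, whatever its degrees and whatever $g$ is. And a recursion over all pieces replaces the selection of a single piece in \cite{HKb}, which is where a factor of about $g$ was lost.

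Several other ideas are borrowed. Postle and Thomas \cite{PT} derive $O(g)$ bounds from linear isoperimetric inequalities, for colouring-critical graphs. Linked sequences of separations are a classical tool for bounding obstructions \cite{Lag}. Baste, Sau and Thilikos \cite{BST} pass from sublinear treewidth to linear size for representatives of boundaried graphs. Additivity of the Euler genus over two vertices is used in a similar way for irreducible triangulations \cite{JW}. Our planarization lemma is a variant of a known one \cite{DV}.

\paragraph{Algorithmic implications.}
The constant in Theorem~\ref{thm:main} is computable, although very large. There are $2^{O(g\log g)}$ graphs with $O(g)$ vertices and edges, and each has $2^{O(g\log g)}$ signed rotation systems. Hence the excluded minors for the nonorientable surface of Euler genus $g\ge2$ can be listed in time $2^{O(g\log g)}$. The linear bound also extends to forbidden subdivisions (Corollary~\ref{cor:top}), so a graph that does not embed in this surface contains a subdivision of a graph with $O(g)$ edges that certifies it.

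\section{Overview of the proof and the paper}

Let $G$ satisfy the hypotheses of Theorem~\ref{thm:general}, and let $m$ be its number of edges. A \emph{piece} is a planar part of $G$, possibly after splitting some vertices, that is attached to the rest through its \emph{terminals}. The proof has four steps.

\begin{itemize}
\item \textbf{A piece with $k$ terminals has only $O(\log k)$ nested cycles that avoid and enclose no terminal (Proposition~\ref{prop:nested}).} Otherwise we delete an innermost edge, embed what remains, and repair the embedding along a minimum cut. It follows that the piece has treewidth $O(\sqrt k\log k)$.

\item \textbf{There is no long chain of small separations in a part of small genus (Proposition~\ref{prop:chain}).} In a long chain, some section is embedded in one of boundedly many ways. By Ramsey's theorem the whole chain fits in the space occupied by that section. Together with the first step, this bounds the size of a piece by a function of $k$.

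\item \textbf{A piece with $k$ terminals has $O(k)$ edges (Proposition~\ref{prop:iso}).} We cut it recursively along separators of size $o(k)$ until the number of terminals is bounded.

\item \textbf{The whole graph is a piece with $\varepsilon m+O(g/\varepsilon)$ terminals (Lemma~\ref{lem:planarize}).} For small $\varepsilon$, the third step then gives $m=O(g)$.
\end{itemize}

Sections~\ref{sec:def} and~\ref{sec:prelim} contain the definitions and preliminary results. The first two steps are in Section~\ref{sec:tools} and the third is in Section~\ref{sec:piece}. Section~\ref{sec:main} proves Theorems~\ref{thm:main}, \ref{thm:general} and~\ref{thm:lower}.

\section{Definitions and Notation}\label{sec:def}

\subsubsection*{Edge sets and bridges}
Graphs are finite. The graphs whose size we bound are simple. Loops and parallel edges may appear in constructions, and they do not affect embeddability.

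For $X\subseteq E(G)$, the subgraph $G[X]$ consists of the edges of $X$ and their ends. The \emph{boundary} $\partial X$ is the set of vertices incident both with an edge of $X$ and with an edge outside $X$. The function $\lambda(X)=|\partial X|$ is submodular. A \emph{chain} is a strictly increasing sequence of edge sets, and its \emph{length} is its number of members.

A \emph{bridge} on a set $U\subseteq V(G)$ is either an edge with both ends in $U$, or a component of $G-U$ together with its edges to $U$ and their ends. Its vertices in $U$ are its \emph{attachments}.

\subsubsection*{Surfaces and genus}
We follow \cite{MT}. Unless a boundary is mentioned, surfaces are compact, connected and without boundary. Embeddings need not be cellular. The Euler genus of a surface $S$ is $\eg(S)=2-\chi(S)$, and $\eg(G)$ is the least Euler genus of a surface in which $G$ embeds.

Let $K$ be a graph embedded in $S$. Its \emph{induced genus} $\gamma(K)$ is the sum of the Euler genera of the surfaces obtained from a regular neighbourhood of $K$ by capping every boundary circle with a disc. Equivalently, $\gamma(K)$ is the rank of the intersection form of $H_1(S;\mathbb Z_2)$ restricted to the span of the cycles of $K$.

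Let $c$ be a vertex of an embedded graph, with incident edges numbered $e_1,\dots,e_p$. An index $i$, taken modulo $p$, is a \emph{break} at $c$ if $p\ge4$ and the edges $e_i,e_{i+1}$ are not consecutive around $c$. There is no break exactly when the cyclic order around $c$ is $e_1,\dots,e_p$ or its reverse.

\subsubsection*{Critical graphs}
Fix a graph $G$ and integers $g,\delta\ge0$. A surface is \emph{forbidden} if it has Euler genus at most $g$ and $G$ does not embed in it. We call $G$ \emph{$(g,\delta)$-critical} if it has an edge, $\eg(G)\ge g-\delta$, and every proper minor of $G$ embeds in some forbidden surface. Such a graph has no isolated vertex.

\subsubsection*{Pieces}
A \emph{planar splitting} of $G$ is a planar graph $G^*$ with the same edge set, from which $G$ is obtained by identifying vertices. A vertex of $G^*$ is \emph{split} if it is identified with another vertex. For $X\subseteq E(G)$, we call $G^*[X]$ a \emph{piece}. Its \emph{terminals} are those of its vertices that are split or incident with an edge outside $X$. Their number is $\kappa(X)$. A vertex of the piece that is not a terminal is also a vertex of $G$, with the same incident edges.

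\section{Preliminary results}\label{sec:prelim}

\subsection{Basic results on graphs on surfaces}

The facts in the first lemma are standard.

\begin{lem}\label{lem:basic}
In (a)--(c), the graphs are embedded in a surface $S$.
\begin{enumerate}
\item[(a)] A graph $K$ has an embedding in a surface of Euler genus $\gamma(K)$ that agrees with the given one on a regular neighbourhood of $K$. It can be taken cellular if $K$ is connected.
\item[(b)] Deleting vertices or edges, or contracting edges in $S$, does not increase $\gamma$.
\item[(c)] If $K_1,\dots,K_n$ are disjoint, then $\sum_i\gamma(K_i)\le\eg(S)$.
\item[(d)] The Euler genus of a disjoint union of graphs is at most the sum of their Euler genera. Adding an edge or identifying two vertices increases the Euler genus by at most $2$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), take the connected sum of the capped components of the neighbourhood. For (b), the span of the cycles can only shrink. For (c), the spans are mutually orthogonal and $\dim H_1(S;\mathbb Z_2)=\eg(S)$. For (d), take a connected sum or add a handle.
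\end{proof}

By (d), a $(g,\delta)$-critical graph has Euler genus at most $g+2$. Also, $G$ is obtained from the disjoint union of $G[E(G)\setminus X]$ and the planar graph $G^*[X]$ by at most $\kappa(X)$ identifications, and $G[X]$ is obtained from $G^*[X]$ by at most as many. Hence
\begin{equation}\label{eq:glue}
\eg(G)\le\eg\bigl(G[E(G)\setminus X]\bigr)+2\kappa(X)
\qquad\text{and}\qquad
\eg(G[X])\le2\kappa(X).
\end{equation}

\begin{theo}[Miller \cite{Mil}, Archdeacon \cite{Arch86}]\label{thm:miller}
If two graphs $G_1,G_2$ share at most two vertices, then $\eg(G_1\cup G_2)\ge\eg(G_1)+\eg(G_2)$.
\end{theo}

The next two lemmas show that breaks force genus and that they can be repaired at a proportional cost.

\begin{lem}\label{lem:wheel}
Let $p\ge4$. Let $W$ consist of a cycle $x_1\dots x_p$ and two nonadjacent vertices $c,d$ that are adjacent to every $x_i$. If $W$ is embedded with $b$ breaks at $c$, for the numbering $cx_1,\dots,cx_p$, then $\gamma(W)\ge b/4$.
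\end{lem}

\begin{proof}
By Lemma~\ref{lem:basic}(a), we may assume that the embedding is cellular and of Euler genus $\gamma(W)$. There are $p+2$ vertices and $3p$ edges, and so $f=2p-\gamma(W)$ faces. The graph $W$ has exactly $2p$ triangles. Each bounds at most one face, since all degrees exceed $2$. If $i$ is a break, then $cx_ix_{i+1}$ bounds no face. So at most $2p-b$ faces have length $3$, and the others have length at least $4$. Therefore
\[6p\ge4f-(2p-b)=6p-4\gamma(W)+b.\qedhere\]
\end{proof}

\begin{lem}\label{lem:repair}
Let $G=G_0\cup B$ with $V(G_0)\cap V(B)=\{z_1,\dots,z_p\}$. Suppose that $B$ is drawn in a disc, together with disjoint arcs that join $z_1,\dots,z_p$ to the boundary in this cyclic order and otherwise avoid $B$. Let $K$ be obtained from $G_0$ by adding a vertex $c$ and edges $cz_1,\dots,cz_p$. If $K$ embeds in a surface $S$ with $b$ breaks at $c$, then $\eg(G)\le\eg(S)+b$. If $b=0$, then $G$ embeds in $S$.
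\end{lem}

\begin{proof}
Remove a small open disc around $c$. If $b=0$, glue in the disc containing $B$, matching its arcs with the edges $cz_i$.

Otherwise the breaks cut the cyclic sequence $1,\dots,p$ into $b$ intervals. The edges of each interval are consecutive around $c$, in the same or the reverse order. Join the boundary of the hole to the boundary of the disc containing $B$ by $b$ bands, one for each interval and twisted if necessary. Route the edges of each interval through its band, and cap the boundary circles. The resulting surface has Euler characteristic at least $\chi(S)-b$.

In both cases the two copies of each $z_i$ are joined by an edge. Contracting these edges gives an embedding of $G$.
\end{proof}

\subsection{Treewidth}

We use three published results.

\begin{theo}\label{thm:tw}
Let $H$ be a graph and $w\ge1$.
\begin{enumerate}
\item[(a)] \cite[(6.2)]{RST} If $H$ is planar and has no $r\times r$ grid minor, then $\tw(H)\le6r-5$.
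\item[(b)] \cite[(2.6)]{GM2} Let $\tw(H)<w$ and $T\subseteq V(H)$. Then $H$ is the union of edge-disjoint subgraphs $H_1,H_2$ with $|V(H_1)\cap V(H_2)|\le w$, such that each of $V(H_1)\setminus V(H_2)$ and $V(H_2)\setminus V(H_1)$ contains at most $\frac23|T|$ vertices of $T$.
\item[(c)] \cite[(5.1)]{GM10} If $\tw(H)<w$, then $H$ has branchwidth at most $w$. Thus, if $H$ has an edge, there is a rooted binary tree whose leaves are the edges of $H$, such that the set of leaves below each node has a boundary of size at most $w$ in $H$.
\end{enumerate}
\end{theo}

\subsection{Separators in a critical graph}

The following uncrossing argument is valid in any graph.

\begin{lem}\label{lem:linked}
Let $L\ge2$. Suppose that $X\subseteq E(G)$ contains a chain of length $L^{t+1}$ whose members satisfy $\lambda\le t$. Then there are an integer $s\le t$, a chain $Y_1\subsetneq\dots\subsetneq Y_L\subseteq X$ with $\lambda(Y_i)=s$ for all $i$, and $s$ disjoint paths with the following properties. Each path $P$ meets each $\partial Y_i$ in exactly one vertex $x_{P,i}$. These vertices occur in order along $P$, possibly with repetitions, and for $i<j$ the edges of $P$ between $x_{P,i}$ and $x_{P,j}$ lie in $Y_j\setminus Y_i$.
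\end{lem}

\begin{proof}
Let $s\ge0$ be least such that $X$ contains a chain of length at least $L^{s+1}$ whose members satisfy $\lambda\le s$. Among such chains, take one with as many members satisfying $\lambda<s$ as possible. By the choice of $s$, there are fewer than $L^s$ of these members. They cut the others, which number more than $L^s(L-1)$, into at most $L^s$ runs. So there are $L$ consecutive members $Y_1,\dots,Y_L$ with $\lambda=s$.

Let $Z$ minimize $\lambda$ subject to $Y_1\subseteq Z\subseteq Y_L$, and suppose that $\lambda(Z)<s$. By submodularity and the choice of $Z$, all the sets in
\[Y_1=Y_1\cap Z\subseteq\dots\subseteq Y_L\cap Z=Z=Y_1\cup Z\subseteq\dots\subseteq Y_L\cup Z=Y_L\]
satisfy $\lambda\le s$. At least $L$ of them are distinct, because each $Y_{i+1}\setminus Y_i$ meets $Z$ or its complement. Substituting them for $Y_1,\dots,Y_L$ contradicts the choice of the chain. So $\lambda(Z)\ge s$.

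Let $R$ be $G[Y_L\setminus Y_1]$ together with the vertices of $\partial Y_1\cup\partial Y_L$. If $(R_1,R_2)$ is a separation of $R$ with $\partial Y_1\subseteq V(R_1)$ and $\partial Y_L\subseteq V(R_2)$, then $\partial(Y_1\cup E(R_1))\subseteq V(R_1)\cap V(R_2)$. Its order is therefore at least $s$. By Menger's theorem, $R$ has $s$ disjoint paths from $\partial Y_1$ to $\partial Y_L$.

The first vertex of such a path $P$ is incident with an edge of $Y_i$, and the last with an edge outside $Y_i$. So $P$ meets $\partial Y_i$, and it does so exactly once since $|\partial Y_i|=s$. The edges of $P$ before that vertex lie in $Y_i$, and those after it do not. The remaining assertions follow.
\end{proof}

\begin{lem}\label{lem:bridges}
Let $G$ be $(g,\delta)$-critical and $t\ge1$. Let $U\subseteq V(G)$ and $X\subseteq E(G)$ satisfy $|U|\le t$ and $\eg(G[X])\le t$. Then at most $2^t(2t+2)$ bridges on $U$ have all their edges in $X$.
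\end{lem}

\begin{proof}
We consider only bridges contained in $X$. Euler's formula gives $\eg(K_{3,n})\ge(n-2)/2$. So any three vertices of $U$ are common attachments of at most $2t+2$ bridges.

Now fix $W\subseteq U$ with $|W|\le2$, and consider the bridges $B$ whose set of attachments is $W$. Let $B^+$ be $B$, with a new edge joining the vertices of $W$ if $|W|=2$. The union of the graphs $B^+$ has Euler genus at most $t+2$. By Theorem~\ref{thm:miller}, at most $t+2$ of them are nonplanar.

If $|W|\le1$, then no $B^+$ is planar. Indeed, we could otherwise delete $B$, embed the rest in a forbidden surface, and add $B$ back in a small disc. If $|W|=2$, then at most one $B^+$ is planar. Indeed, given two such bridges, we could replace them by a single edge, embed this proper minor in a forbidden surface, and draw both bridges in a thin neighbourhood of that edge.

So each subset of $U$ of size at most three accounts for at most $2t+2$ bridges.
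\end{proof}

\section{Structural tools for the main proof}\label{sec:tools}

Throughout this section and the next, $G$ is $(g,\delta)$-critical and $G^*$ is any planar splitting of $G$. No bound will depend on $g$, $G$ or $G^*$.

\subsection{Nested cycles}

\begin{prop}\label{prop:nested}
Let $H=G^*[X]$ be a connected piece with at most $k$ terminals, drawn in the sphere. Let $C_1,\dots,C_{3n}$ be disjoint cycles of $H$ that bound closed discs $D_1\subseteq\dots\subseteq D_{3n}$. If $D_{3n}$ contains no terminal, then
\[n\le\delta+1+\log_{5/4}(2k+1).\]
\end{prop}

\begin{proof}
The part of $H$ in $D_{3n}$ is a subgraph of $G$, and every edge of $G$ with an end in the interior of $D_{3n}$ lies in $D_{3n}$. Choose an edge $e$ of $C_1$ and embed $G-e$ in a forbidden surface $S$. Discs and annuli will refer to the drawing of $H$ in the sphere. Induced genera and breaks will refer to $S$.

For $1\le j\le n$, let $L_j$ be the subgraph of $G-e$ drawn in the closed annulus between $C_{3j-2}$ and $C_{3j}$. These subgraphs are pairwise disjoint. Put $h_j=\gamma(L_j)$ and $\eta_j=h_1+\dots+h_j$, with $\eta_0=0$.

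\begin{claim}\label{cl:growth}
For $1\le j\le n$, we have $h_j\ge1$ and $h_j\ge(\eta_{j-1}-\delta)/4$.
\end{claim}

\begin{claimproof}
Write $C=C_{3j-2}$ and $C'=C_{3j}$. Apply Menger's theorem in $L_j$ with $C$ contracted to a vertex. We obtain paths $P_1,\dots,P_p$ from $C$ to $C'$ and a set $Z=\{z_1,\dots,z_p\}$ with $z_i\in V(P_i)\setminus V(C)$, such that:
\begin{itemize}
\item the paths are pairwise disjoint outside $C$, and each meets $C\cup C'$ only in its ends;
\item $Z$ meets every path of $L_j$ from $C$ to $C'$.
\end{itemize}
Number the paths in the cyclic order of their ends on $C'$.

Let $A$ be the vertex set of the component of $G-Z$ that contains $C$. Since $H$ is connected, $A$ contains every vertex in $D_{3j-2}$. By the choice of $Z$, it lies in the interior of $D_{3j}$. The vertices of $P_i$ before $z_i$ are in $A$, and the others are not.

Let $B$ be the subgraph formed by the edges of $G$ with an end in $A$. Then $G=(G-A)\cup B$, and these two graphs share exactly the vertices of $Z$. The graph $B$ is drawn in a disc slightly larger than $D_{3j}$. The subpaths of the $P_i$ from $z_i$ to $C'$ extend to disjoint arcs that reach the boundary of this disc in the order $1,\dots,p$ and meet $B$ only in $Z$. So Lemma~\ref{lem:repair} applies, with $G_0=G-A$. Let $K$ be the graph defined there.

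Let $Q$ be a spanning path of $C$ that avoids $e$, and put
\[O=(G-A)\cup Q\cup P_1\cup\dots\cup P_p.\]
This is a subgraph of $G-e$ disjoint from $L_1,\dots,L_{j-1}$. Contract $Q$ in $S$ to a vertex $c$, and shorten the part of each $P_i$ up to $z_i$ to a single edge. This turns $O$ into an embedding of $K$ in $S$. Let $b$ be its number of breaks at $c$.

Since $S$ is forbidden, Lemma~\ref{lem:repair} gives $b\ge1$. In particular $p\ge4$. By Lemma~\ref{lem:basic}(b) and (c), we have $\gamma(K)\le g-\eta_{j-1}$. By Lemma~\ref{lem:basic}(a), $K$ embeds with the same $b$ breaks in a surface of Euler genus at most $g-\eta_{j-1}$. A second application of Lemma~\ref{lem:repair} gives
\[g-\delta\le\eg(G)\le g-\eta_{j-1}+b.\]
Thus $b\ge\max(1,\eta_{j-1}-\delta)$.

It remains to prove that $h_j\ge b/4$. The paths $P_i$ cut the annulus into $p$ sectors. The cycle $C_{3j-1}$ separates $C$ from $C'$, so it crosses each sector. Hence, for each $i$ modulo $p$, it contains a path through the $i$th sector from an interior vertex of $P_i$ to an interior vertex of $P_{i+1}$, internally disjoint from $P_1,\dots,P_p$.

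Now contract $Q$ to $c$, a spanning path of $C'$ to a vertex $d$, and the interior of each $P_i$ to a vertex $x_i$. With the paths just found, this gives the graph $W$ of Lemma~\ref{lem:wheel} as a minor of $L_j$. The edges at $c$ are the first edges of the $P_i$, just as in $K$, so $W$ is embedded in $S$ with $b$ breaks at $c$. By Lemmas~\ref{lem:basic}(b) and~\ref{lem:wheel}, $h_j\ge\gamma(W)\ge b/4$. As $h_j$ is an integer, the claim follows.
\end{claimproof}

We may assume that $n\ge\delta+1$. By Claim~\ref{cl:growth}, $\eta_{\delta+1}-\delta\ge1$ and $\eta_j-\delta\ge\frac54(\eta_{j-1}-\delta)$ for all $j$. So $\eta_n-\delta\ge(5/4)^{n-\delta-1}$.

On the other hand, $F=G[E(G)\setminus X]$ is a subgraph of $G-e$ disjoint from all the $L_j$. Hence $\eg(F)\le g-\eta_n$. By \eqref{eq:glue}, $g-\delta\le g-\eta_n+2k$, that is, $\eta_n-\delta\le2k$. The proposition follows.
\end{proof}

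\begin{cor}\label{cor:tw}
There is a constant $a$, depending only on $\delta$, such that $\tw(G^*[X])+1\le ax^{2/3}$ whenever $x\ge1$ and $\kappa(X)\le x$.
\end{cor}

\begin{proof}
The terminals of a component of a piece are terminals of the piece, so we may assume that $H=G^*[X]$ is connected. Draw it in the sphere. Put
\[k=\lfloor x\rfloor,\qquad n=\lceil\delta+2+\log_{5/4}(2k+1)\rceil,\qquad r=6n(\lfloor\sqrt k\rfloor+1).\]

Suppose that $H$ has an $r\times r$ grid minor. This grid is a subdivision of a $3$-connected graph, so the drawing that it inherits is the standard one. It contains more than $k$ disjoint $6n\times6n$ subgrids, each with $3n$ concentric cycles. The corresponding cycles of $H$ form more than $k$ nested families whose outermost discs are pairwise disjoint. One of these discs contains no terminal, contrary to Proposition~\ref{prop:nested}.

By Theorem~\ref{thm:tw}(a), $\tw(H)+1\le6r=O\bigl(\sqrt x\,(\delta+\log 2x)\bigr)$.
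\end{proof}

\subsection{Chains of small separations}

\begin{prop}\label{prop:chain}
For every $t\ge1$ there is an integer $M$, depending only on $t$ and $\delta$, with the following property. If $X\subseteq E(G)$ and $\eg(G[X])\le t$, then $X$ contains no chain of length $M$ whose members satisfy $\lambda\le t$.
\end{prop}

\begin{proof}
Suppose that $X$ contains a sufficiently long such chain. We first pass to a chain with more structure. At each stage, the length needed is bounded in terms of $t$ and $\delta$.

\paragraph{Hubs and strands.}
Take a long chain $(Y_i)$ and at most $t$ paths as in Lemma~\ref{lem:linked}. By the pigeonhole principle, we may pass to a subchain in which, for each path $P$, the vertices $x_{P,i}$ are either all equal or all distinct. In the first case we call their common value a \emph{hub}. In the second we call $P$ a \emph{strand}. Let $U$ be the set of hubs. Then $\partial Y_i\cap\partial Y_{i+1}=U$, and consequently
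\begin{equation}\label{eq:hub}
\text{a vertex incident with an edge of $Y_i$ and with an edge outside $Y_{i+1}$ is a hub.}
\end{equation}

By Lemma~\ref{lem:bridges}, we may pass to a long block of consecutive members such that no bridge on $U$ has all its edges in the difference of two members. For $i<j$, let $R_{ij}$ be $G[Y_j\setminus Y_i]$ together with the vertices of $U$. No edge of $R_{ij}$ joins two hubs. Moreover, every component of $R_{ij}-U$ contains the segment from $x_{P,i}$ to $x_{P,j}$ of some strand $P$. Otherwise the component would avoid $\partial Y_i\cup\partial Y_j$, and it would give a bridge on $U$ contained in $Y_j\setminus Y_i$. In particular, there is at least one strand, and $R_{ij}-U$ has at most $t$ components.

\paragraph{Patterns.}
The \emph{labels} are the hubs and two symbols $P^-,P^+$ for each strand $P$. The graph $R_{ij}$ has one \emph{root} for each label: the hub $u$ for the label $u$, the vertex $x_{P,i}$ for $P^-$, and the vertex $x_{P,j}$ for $P^+$.

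A \emph{pattern} is a disjoint union of spheres with holes, with at most $5t^4$ \emph{marked} points on its boundary, each carrying a label. We require that every component has a boundary circle and that every boundary circle has a marked point. Up to homeomorphisms preserving marked points and labels, the number of patterns is bounded by a function of $t$.

Let $R^*$ be a graph drawn in a pattern, with the marked points among its vertices. Identify the marked points that have the same label, and add an isolated vertex for each unused label. If $R_{ij}$ is a minor of the resulting graph, in such a way that the branch set of each root contains the vertex with the same label, we say that $R_{ij}$ \emph{fits} the pattern.

Put $n=2^t(\delta+5t)+1$. By Ramsey's theorem, we may pass to a subchain $Y_0\subsetneq\dots\subsetneq Y_{2n+2}$ in which all the graphs $R_{ij}$ fit exactly the same patterns. Cut each strand $P$ down to its segment from $x_{P,0}$ to $x_{P,2n+2}$. Put
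\[\bar R=R_{0,2n+2}\qquad\text{and}\qquad F=G\bigl[E(G)\setminus E(\bar R)\bigr].\]
Then $G=F\cup\bar R$, and the vertices shared by $F$ and $\bar R$ are the roots of $\bar R$. There are at most $2t$ roots, and $\eg(\bar R)\le t$. So Lemma~\ref{lem:basic}(d) gives
\begin{equation}\label{eq:F}
\eg(F)\ge\eg(G)-5t\ge g-\delta-5t.
\end{equation}

\paragraph{An embedded subgraph.}
Call the $n$ graphs $R_{i-1,i}$ with $i=3,5,\dots,2n+1$ the \emph{sections}. Let $G'$ be the union of $F$, the strands and the sections. By \eqref{eq:hub}, the vertex $x_{P,1}$ of a strand $P$ has degree two in $G'$. So $G'$ is a subdivision of a proper minor of $G$, and it embeds in a forbidden surface $S$.

For each section $R$, take a regular neighbourhood $\Sigma_R$ of $R-U$ in $S$. By \eqref{eq:hub}, we can choose these neighbourhoods disjoint from each other and from $F$. The \emph{legs} of $R$ are the edges of $G'$ that leave $R-U$. Each crosses the boundary of $\Sigma_R$ once. By \eqref{eq:hub} again, the legs are the edges of $R$ incident with hubs and two edges of each strand, one before $R$ and one after it. Label the point where a leg crosses the boundary by the corresponding hub, or by $P^-$ or $P^+$.

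Call a section $R$ \emph{bad} if some component $\Sigma$ of $\Sigma_R$ has one of the following properties:
\begin{enumerate}
\item[(i)] $\Sigma$ is not a sphere with holes;
\item[(ii)] $\Sigma$ is a sphere with holes, and two of its boundary circles carry the same hub label;
\item[(iii)] a boundary circle of $\Sigma$ has four points labelled $u,v,u,v$ in this cyclic order, where $u$ and $v$ are distinct hubs.
\end{enumerate}

\begin{claim}\label{cl:good}
Some section is not bad.
\end{claim}

\begin{claimproof}
For each bad section $R$, we draw a new graph $K_R$, a subdivision of $K_5$. It uses only $\Sigma_R$, the legs from $R$ to hubs, and at most two hubs.

In case (i), $K_5$ embeds in $\Sigma$. In case (ii), let $y,z$ be points with the same label $u$ on different boundary circles. Draw $K_5-yz$ in $\Sigma$, with the triangle on its other three vertices separating the two circles. Complete it by the path from $y$ to $z$ through $u$ along the two legs. In case (iii), take a thin disc in $\Sigma$ along a boundary arc containing the four points, and draw in it a wheel with these points as its rim vertices. Join the two pairs of opposite rim vertices through $u$ and through $v$.

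Fix a set $W\subseteq U$ of size at most two, and suppose that $\ell$ of the graphs $K_R$ meet $U$ exactly in $W$. These graphs and $F$ pairwise meet only in vertices of $W$, and their union is embedded in $S$. Repeated use of Theorem~\ref{thm:miller} gives $\eg(F)+\ell\le g$. By \eqref{eq:F}, $\ell\le\delta+5t$. So at most $2^t(\delta+5t)<n$ sections are bad.
\end{claimproof}

Fix a section $R$ that is not bad. Let $\widehat\Sigma$ be obtained from $\Sigma_R$ by capping the boundary circles that no leg crosses.

\begin{claim}\label{cl:pattern}
We can mark some of the labelled points, including all those with a label $P^-$ or $P^+$, so that $\widehat\Sigma$ becomes a pattern that $R$ fits.
\end{claim}

\begin{claimproof}
The surface $\Sigma_R$ has at most $t$ components. Each is a sphere with holes and is crossed by a strand. Since (ii) fails, at most $t^2$ boundary circles carry hub labels. Cut the boundary circles at the at most $2t$ points with strand labels, and cut each other circle that carries a label at an arbitrary unlabelled point. This gives at most $2t+t^2$ arcs.

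On each arc, group the points with hub labels into maximal runs of equal labels. Since (iii) fails, an ordered pair $(u,v)$ occurs at most once as the labels of two successive runs. So each arc has at most $t^2$ runs. Mark one point of each run, and all points with strand labels. At most $2t+(2t+t^2)t^2\le5t^4$ points are marked, and $\widehat\Sigma$ is a pattern.

Let $R^*$ consist of $R-U$, the parts of the legs inside $\Sigma_R$, and, for each run, the boundary path from its first point to its last. Identify the marked points with equal labels. Then contract the boundary paths and the parts of the strand legs. This yields $R$ with its roots, once an isolated vertex is added for each unused label.
\end{claimproof}

\paragraph{Embedding $G$.}
By the choice of the chain, $\bar R$ also fits $\widehat\Sigma$. Let $\bar R^*$ be a graph drawn in $\widehat\Sigma$ that shows this. After a homeomorphism fixing the boundary, $\bar R^*$ avoids the caps, and so it is drawn in $\Sigma_R\subseteq S$. Erase the old drawing inside $\Sigma_R$ and draw $\bar R^*$ in its place. Outside $\Sigma_R$, keep only:
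\begin{itemize}
\item the graph $F$;
\item for each marked point with a hub label, the part of its leg that joins it to that hub;
\item for each strand $P$, its part from $x_{P,0}$ to the point labelled $P^-$, and its part from the point labelled $P^+$ to $x_{P,2n+2}$.
\end{itemize}
Contracting the arcs in the last two items identifies each marked point with the root of $\bar R$ that has the same label. The resulting graph is embedded in $S$ and has $F\cup\bar R=G$ as a minor. This is impossible, since $S$ is forbidden.
\end{proof}

\section{Bound on the order of a planar piece}\label{sec:piece}

Fix $\delta$. For real $x\ge1$, let $f(x)$ be the supremum of $|X|$ over all $g$, all $(g,\delta)$-critical graphs $G$, all planar splittings of $G$, and all $X\subseteq E(G)$ with $\kappa(X)\le x$. The function $f$ is nondecreasing. Let $a$ be the constant of Corollary~\ref{cor:tw}.

\begin{lem}\label{lem:finite}
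The value $f(x)$ is finite for every $x\ge1$.
\end{lem}

\begin{proof}
Let $X$ be nonempty with $\kappa(X)\le x$, and put $t=\lceil2x+ax^{2/3}\rceil$. By \eqref{eq:glue}, $\eg(G[X])\le t$. Apply Theorem~\ref{thm:tw}(c) to $G^*[X]$, using Corollary~\ref{cor:tw}. The binary tree has a path from a leaf to the root with at least $\log_2|X|$ nodes, and the corresponding edge sets form a chain.

Let $Y$ be a member of this chain. Each vertex of its boundary in $G$ comes from a terminal or from a vertex of its boundary in $G^*[X]$. So $\lambda(Y)\le x+ax^{2/3}\le t$. By Proposition~\ref{prop:chain}, $|X|<2^M$, where $M$ depends only on $t$ and $\delta$.
\end{proof}

We can now prove the isoperimetric inequality.

\begin{prop}\label{prop:iso}
There is an integer $C\ge1$, depending only on $\delta$, such that $|X|\le C(\kappa(X)+1)$ for every $X\subseteq E(G)$.
\end{prop}

\begin{proof}
Choose an integer $x_0\ge48$ such that $20ax^{2/3}\le x^{3/4}$ for all $x\ge x_0$. Put $C_0=f(x_0)+1$, which is finite by Lemma~\ref{lem:finite}. We show, by induction on $\lceil x\rceil$, that
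\begin{equation}\label{eq:ind}
f(x)\le C_0\,(x-x^{3/4})\qquad\text{for all }x\ge x_0/3.
\end{equation}
For $x\le x_0$ this holds because $x\ge16$, so that $x-x^{3/4}\ge1$.

Let $x>x_0$ and $\kappa(X)\le x$. Put $w=ax^{2/3}$, so that $w\le x^{3/4}/20$. Apply Theorem~\ref{thm:tw}(b) to $G^*[X]$ and its set of terminals, and let $X_1,X_2$ be the edge sets of the two sides. A terminal of $G^*[X_i]$ is either a terminal of $G^*[X]$ or one of the at most $w$ vertices common to the two sides. Hence there are real numbers $x_1,x_2\in[x/3,2x/3]$ with
\[x_1+x_2=x\qquad\text{and}\qquad\kappa(X_i)\le x_i+w\quad(i=1,2).\]
Since $x_0/3\le x_i+w\le x-1$, the induction hypothesis gives
\[|X|=|X_1|+|X_2|\le C_0\bigl(x+2w-x_1^{3/4}-x_2^{3/4}\bigr).\]
By concavity, $x_1^{3/4}+x_2^{3/4}\ge\bigl((1/3)^{3/4}+(2/3)^{3/4}\bigr)x^{3/4}\ge1.1\,x^{3/4}$. As $2w\le0.1\,x^{3/4}$, this proves \eqref{eq:ind}.

It follows that $|X|\le C_0\max(\kappa(X),x_0)$ for every $X$. We take $C=C_0x_0$.
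\end{proof}

\section{Main proof}\label{sec:main}

\subsection{Planar splittings with few split vertices}

\begin{lem}\label{lem:planarize}
Let $G$ be a graph with $m$ edges, no isolated vertex, and Euler genus at most $h$. For every integer $q\ge1$, it has a planar splitting with at most $12m/q+24qh$ split vertices.
\end{lem}

\begin{proof}
Embed $G$ in a surface $S$ of Euler genus at most $h$. Replace each vertex $v$ by a path on $\deg(v)$ vertices, attaching one edge of $G$ to each vertex of the path in the cyclic order around $v$. This gives a graph $J$ embedded in $S$, with maximum degree at most $3$ and at most $3m$ edges.

Take a breadth-first spanning forest of $J$, and partition the vertices into layers by their distance from the roots. For some residue $\rho$, at most $3m/q$ edges join layers $i-1$ and $i$ with $i\equiv\rho\pmod q$. Let $D_0$ be the set of these edges. It cuts $J$ into \emph{bands} $B_1,B_2,\dots$, each made of at most $q$ consecutive layers.

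Let $J_j$ be the subgraph of $J$ induced by the first $j$ bands. Let $V_j\subseteq H_1(S;\mathbb Z_2)$ be the span of its cycles, with $V_0=0$. The fundamental cycles of $J_j$ with respect to the forest span $V_j$. Choose $\dim V_j-\dim V_{j-1}$ of them that span $V_j$ together with $V_{j-1}$. Each has at most two vertices in each layer, and hence at most $2q$ vertices in $B_j$. Let $D_j$ be the set of all edges of $J$ incident with a vertex of $B_j$ that lies on one of these chosen cycles. Put $D=D_0\cup D_1\cup\cdots$. Since $\dim H_1(S;\mathbb Z_2)\le h$,
\[|D|\le3m/q+6qh.\]

Each component of $J-D$ lies in one band $B_j$. Its cycles are disjoint from $J_{j-1}$ and from the cycles chosen for $j$, so they are orthogonal to $V_j$. They also belong to $V_j$. The component therefore has induced genus $0$, and $J-D$ is planar.

In $J-D$, contract the remaining edges of the paths that replaced the vertices of $G$. Then add each edge of $D\cap E(G)$ as a separate component with two new ends. The result is a planar splitting $G^*$ of $G$ with $|V(G^*)|-|V(G)|\le2|D|$. A vertex of $G$ with $\ell\ge2$ copies contributes $\ell-1\ge\ell/2$ to this difference. So there are at most $4|D|$ split vertices.
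\end{proof}

\subsection{Bound on the order of $G$}

\begin{prop}\label{prop:critical}
Every $(g,\delta)$-critical graph has at most $2400\,C^2(g+1)$ edges, where $C$ is the constant of Proposition~\ref{prop:iso}.
\end{prop}

\begin{proof}
Let $G$ be such a graph, with $m$ edges. Apply Lemma~\ref{lem:planarize} with $h=g+2$ and $q=24C$. The terminals of the piece with edge set $E(G)$ are split vertices. By Proposition~\ref{prop:iso},
\[m\le C\Bigl(\frac{m}{2C}+576\,C(g+2)+1\Bigr).\]
Hence $m\le1152\,C^2(g+2)+2C\le2400\,C^2(g+1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The graph in the statement is $(g,\delta)$-critical, so Proposition~\ref{prop:critical} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A graph of Euler genus less than $g$ embeds in the nonorientable surface of Euler genus $g$, as one sees by adding crosscaps. So an excluded minor for this surface has Euler genus at least $g$, and it is $(g,0)$-critical. An excluded minor for the class of graphs of Euler genus at most $g$ is also $(g,0)$-critical. By Proposition~\ref{prop:critical}, these graphs have $O(g)$ edges. They have no isolated vertex, and so they have $O(g)$ vertices.

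For the lower bound, take $g+1$ disjoint copies of $K_{3,3}$. By Theorem~\ref{thm:miller}, this graph has Euler genus at least $g+1$. Each of its proper minors is a disjoint union of a planar graph and $g$ projective-planar graphs, and so it embeds in the nonorientable surface of Euler genus $g$. The graph is thus an excluded minor in both senses, and it has $6(g+1)$ vertices.
\end{proof}

\begin{cor}\label{cor:top}
Let $S$ be the nonorientable surface of Euler genus $g$. Let $G$ be a graph of minimum degree at least $3$ that does not embed in $S$, and suppose that $G-e$ embeds in $S$ for every edge $e$. Then $G$ has at most $3cg$ edges, where $c$ is the constant of Theorem~\ref{thm:main}.
\end{cor}

\begin{proof}
Some excluded minor $G_0$ for $S$ is a minor of $G$. Take a model of $G_0$ whose branch sets are trees. By the minimality of $G$, the model uses every edge. If a vertex of degree $d$ in $G_0$ is represented by a tree with $\ell$ vertices, then $3\ell\le2(\ell-1)+d$, so the tree has fewer than $d$ edges. Hence $|E(G)|\le3|E(G_0)|$.
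\end{proof}

\subsection{A quadratic lower bound for orientable surfaces}

The \emph{face-width} of a graph embedded in the projective plane is the least number of points in which a noncontractible closed curve meets the graph. An embedded graph without isolated vertices is \emph{minimal} if deleting or contracting any edge lowers its face-width. Minimal embeddings of every positive face-width exist, because one such operation lowers the face-width by at most one.

\begin{theo}[Fiedler, Huneke, Richter and Robertson \cite{FHRR}]\label{thm:FHRR}
A graph embedded in the projective plane with face-width $r\ge3$ has orientable genus $\lfloor r/2\rfloor$. If $r\le2$, its orientable genus is at most $1$.
\end{theo}

\begin{theo}[Randby \cite{Ran}]\label{thm:Randby}
A minimal embedding of face-width $r\ge3$ in the projective plane has $2r^2-r$ edges.
\end{theo}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
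Put $r=g+2$, and let $G$ be a graph with a minimal embedding of face-width $r$ in the projective plane. The orientable surface of Euler genus $g$ has $g/2\ge1$ handles. By Theorem~\ref{thm:FHRR}, $G$ has orientable genus $g/2+1$, while every proper minor has orientable genus at most
\[\max\bigl(1,\lfloor(r-1)/2\rfloor\bigr)=g/2.\]
So $G$ is an excluded minor for this surface. In particular, $G$ is simple and nonplanar, and $\eg(G)=1$. By Theorem~\ref{thm:Randby}, it has $2r^2-r=(g+2)(2g+3)$ edges. Euler's formula gives $|E(G)|\le3|V(G)|-3$, so $|V(G)|>(2r^2-r)/3\ge r^2/2$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

The largest excluded minors for the nonorientable surface of Euler genus $g$ have order $\Theta(g)$. The conjecture of \cite{HKb} is therefore true for these surfaces, in a stronger form, and it is false for orientable surfaces. Our constant comes from Ramsey's theorem and is certainly far from the truth.

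For orientable surfaces, the excluded minors that Theorem~\ref{thm:general} does not usefully bound are those whose Euler genus is much smaller than $g$. They also fall outside the standing assumption of \cite{HKb}, so we draw no upper bound for them from Theorem~\ref{thm:HK}.

\begin{prob}
Does every excluded minor for the orientable surface of Euler genus $g$ have $O(g^2)$ vertices?
\end{prob}

By Theorem~\ref{thm:lower}, such a bound would be optimal. It would follow if $c_\delta$ could be taken linear in $\delta$. The obstacle to our method lies in Lemma~\ref{lem:repair}: a repair may need twisted bands, and these can destroy orientability. The work of Mohar and Schrijver \cite{MS}, which relates the orientable genus to curves that block nonorientability, seems a natural starting point.

\begin{thebibliography}{99}
\small

\bibitem{Arch81} D.~Archdeacon. A Kuratowski theorem for the projective plane. \emph{J. Graph Theory} 5 (1981), 243--246.

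\bibitem{Arch86} D.~Archdeacon. The nonorientable genus is additive. \emph{J. Graph Theory} 10 (1986), 363--383.

\bibitem{AH} D.~Archdeacon and P.~Huneke. A Kuratowski theorem for nonorientable surfaces. \emph{J. Combin. Theory Ser. B} 46 (1989), 173--231.

\bibitem{BST} J.~Baste, I.~Sau and D.~M. Thilikos. Hitting minors on bounded treewidth graphs. IV. An optimal algorithm. \emph{SIAM J. Comput.} 52 (2023), 865--912.

\bibitem{DV} H.~N. Djidjev and S.~M. Venkatesan. Planarization of graphs embedded on surfaces. In \emph{Graph-Theoretic Concepts in Computer Science (WG 1995)}, LNCS 1017, 62--72.

\bibitem{FHRR} J.~R. Fiedler, J.~P. Huneke, R.~B. Richter and N.~Robertson. Computing the orientable genus of projective graphs. \emph{J. Graph Theory} 20 (1995), 297--308.

\bibitem{GHW} H.~H. Glover, J.~P. Huneke and C.~S. Wang. 103 graphs that are irreducible for the projective plane. \emph{J. Combin. Theory Ser. B} 27 (1979), 332--370.

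\bibitem{HKa} S.~Houdaigoui and K.~Kawarabayashi. A quasi-polynomial bound for the minimal excluded minors for a surface. arXiv:2510.15212, 2025.

\bibitem{HKb} S.~Houdaigoui and K.~Kawarabayashi. An almost quadratic bound for the minimal excluded minors for a surface. arXiv:2604.02796, 2026.

\bibitem{JW} G.~Joret and D.~R. Wood. Irreducible triangulations are small. \emph{J. Combin. Theory Ser. B} 100 (2010), 446--455.

\bibitem{Lag} J.~Lagergren. Upper bounds on the size of obstructions and intertwines. \emph{J. Combin. Theory Ser. B} 73 (1998), 7--40.

\bibitem{Mil} G.~L. Miller. An additivity theorem for the genus of a graph. \emph{J. Combin. Theory Ser. B} 43 (1987), 25--47.

\bibitem{Moh} B.~Mohar. Graph minors and graphs on surfaces. In \emph{Surveys in Combinatorics 2001}, Cambridge University Press, 145--163.

\bibitem{MS} B.~Mohar and A.~Schrijver. Blocking nonorientability of a surface. \emph{J. Combin. Theory Ser. B} 87 (2003), 2--16.

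\bibitem{MT} B.~Mohar and C.~Thomassen. \emph{Graphs on Surfaces}. Johns Hopkins University Press, 2001.

\bibitem{PT} L.~Postle and R.~Thomas. Hyperbolic families and coloring graphs on surfaces. \emph{Trans. Amer. Math. Soc. Ser. B} 5 (2018), 167--221.

\bibitem{Ran} S.~P. Randby. Minimal embeddings in the projective plane. \emph{J. Graph Theory} 25 (1997), 153--163.

\bibitem{GM2} N.~Robertson and P.~D. Seymour. Graph minors. II. Algorithmic aspects of tree-width. \emph{J. Algorithms} 7 (1986), 309--322.

\bibitem{GM8} N.~Robertson and P.~D. Seymour. Graph minors. VIII. A Kuratowski theorem for general surfaces. \emph{J. Combin. Theory Ser. B} 48 (1990), 255--288.

\bibitem{GM10} N.~Robertson and P.~D. Seymour. Graph minors. X. Obstructions to tree-decomposition. \emph{J. Combin. Theory Ser. B} 52 (1991), 153--190.

\bibitem{RST} N.~Robertson, P.~D. Seymour and R.~Thomas. Quickly excluding a planar graph. \emph{J. Combin. Theory Ser. B} 62 (1994), 323--348.

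\bibitem{Sey} P.~D. Seymour. A bound on the excluded minors for a surface. Manuscript, 1993.

\bibitem{Tho} C.~Thomassen. A simpler proof of the excluded minor theorem for higher surfaces. \emph{J. Combin. Theory Ser. B} 70 (1997), 306--311.

\end{thebibliography}

\end{document}
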